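\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\V{\mathbb{V}}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\X{\mathcal X}
\def\U{\mathcal U}
\def\E{\mathcal E}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\T{\mathcal T}
\def\e{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{prob}[lem]{Problem}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rqe}[lem]{Remark}

\begin{document}

\title{The K-moduli space of Mukai threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the K-moduli space of prime Fano threefolds of genus 12, that is, the Gromov-Hausdorff compactification of the space of K\"ahler-Einstein Mukai threefolds. It is the Proj of the ring of those invariants of nets of quadrics in $\PP^3$ which have degree $354m$ and vanish to order at least $10m$ and $29m$ along the two varieties of block diagonal nets. We identify the four boundary divisors in these terms, and compute the rational Picard group, the canonical class and the CM class. As a consequence we obtain a criterion for K-semistability of singular degenerations.
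\end{abstract}

\maketitle

\section*{Introduction}

Prime Fano threefolds of genus 12, also called Mukai threefolds or threefolds $V_{22}$, form a six dimensional family which has long guided the study of K\"ahler-Einstein metrics. Tian \cite{Ti} found members with finite automorphism group and no such metric, and Donaldson \cite{Do} showed that the Mukai-Umemura threefold has one.

Dinew, G.~Kapustka and M.~Kapustka \cite{DKK} studied the members with a $\C^*$ action through the plane quartics attached to them, in particular through their Hilbert schemes of lines. They asked which singular threefolds lie on the boundary of that subfamily. The subfamily was later described in detail in \cite{KP}, and its smooth members are K\"ahler-Einstein by \cite{CS,Fu}.

The global form of this question is to describe the space of all Gromov-Hausdorff limits of K\"ahler-Einstein Mukai threefolds. This is a projective variety $M^K$, the K-moduli space (see \cite{LWX,Xu}). Let us recall what is known about it. Prokhorov \cite{Pr} divided the degenerations with one node into four types. Denisova and Kaloghiros \cite{DeK} proved that a general threefold of each type is K-polystable. The closest result to ours is due to Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ}. They showed that the K-moduli stack $\M^K$ is smooth, and that its boundary is the union of the four resulting divisors $D_1,\dots,D_4$. As they point out, the usual method of identifying a K-moduli space starts from a candidate compactification, and none was available for this family.

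Our goal is to determine $M^K$ itself. Let $\V=\C^3\otimes S^2\C^4$ be the space of nets of quadrics in $\PP^3$, that is, of triples of symmetric $4\times4$ matrices. The group $G=SL_3\times SL_4$ acts on it. Mukai attached a threefold $X_q$ to a net $q$, and every smooth Mukai threefold arises in this way. Denote by
$$\Sigma_{2,2},\ \Sigma_{1,3}\subset\V$$
the closures of the sets of nets which in some basis are block diagonal, with blocks of sizes $2,2$ and $1,3$ respectively. Put
$$R_m=\{P\in\C[\V]^G\ |\ \deg P=354m,\ \ \mult_{\Sigma_{2,2}}P\geq10m,\ \ \mult_{\Sigma_{1,3}}P\geq29m\},$$
where $P$ is homogeneous and multiplicities are taken at general points.

\begin{thm}\label{main}
There is an isomorphism
$$M^K\simeq\Proj\bigoplus_{m\geq0}R_m,$$
under which a smooth threefold $X_q$ is sent to the point given by evaluation at $q$. If $\lambda$ is the CM line bundle, then $R_m=H^0(M^K,m\lambda)$ for all sufficiently divisible $m$.
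\end{thm}

Thus the limit of a degenerating sequence of K\"ahler-Einstein Mukai threefolds is determined by the values of classical invariants. Two invariants play a special role. Salmon's invariant $I$, of degree 30, vanishes on the nets containing a quadric of rank at most two. The Toeplitz invariant $\Lambda$, of degree 6, vanishes on the nets contained in the span of five squares.

\begin{thm}\label{classes}
On $G$-invariant rational functions on $\PP(\V)$ the orders of vanishing along $D_1,D_2,D_3,D_4$ are respectively
$$\tfrac12\mult_{\Sigma_{2,2}},\qquad \tfrac12\mult_{\Sigma_{1,3}},\qquad \ord_I,\qquad \ord_\Lambda .$$
The space $\Pic(\M^K)_\Q$ is generated by the $D_i$, with the single relation $2D_1+D_3=D_2+5D_4$. Moreover
$$K_{\M^K}=-D_1-D_2-D_3,\qquad 5\lambda=93D_1+16D_2+59D_3 .$$
\end{thm}

The same invariants decide the stability of singular threefolds.

\begin{cor}\label{criterion}
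\begin{enumerate}
\item A $\Q$-Fano degeneration $X$ of smooth Mukai threefolds is K-semistable if and only if some element of $R_m$, with $m>0$ sufficiently divisible, is nonzero at $X$ as a section of $m\lambda$.
\item A nodal Mukai threefold whose nodes are all of type 1, or all of type 4, is K-semistable.
\item There is a K-unstable Mukai threefold whose only singularity is a node of type 2.
\end{enumerate}
\end{cor}

We do not classify K-semistable limits. Since $\lambda$ is ample, it is enough to find its sections, and by \cite{KLPZ} this is a problem in codimension one. In Section \ref{tests} we evaluate $\lambda$, the canonical class and the $D_i$ on three test families, two of which are single singular threefolds with a $\C^*$ action. In Section \ref{lines} we follow the quartic curve of lines as a threefold acquires a node. In Section \ref{boundary} these computations are combined, by means of a volume form with a pole along $I=0$, to recognize the $D_i$ as valuations. The proofs are completed in Section \ref{ring}. The use of test families and section rings is borrowed from the birational geometry of moduli spaces of curves.

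\section{Notation and basic definitions}

We work over $\C$. A node is an ordinary double point. A \emph{nodal Mukai threefold} is a Fano threefold $X$ with at most nodes, with Picard rank one and $(-K_X)^3=22$. Let $\M$ be the stack of all such threefolds, stable or not. Their deformations are unobstructed and their nodes can be smoothed independently \cite{Na}, and the Picard group does not change in a smoothing \cite{JR}. Hence $\M$ is smooth and irreducible of dimension six. The singular threefolds form a normal crossing divisor $D$, with one local branch for each node. We put $\M^\circ=\M\setminus D$.

All families of $\Q$-Fano threefolds are assumed to be $\Q$-Gorenstein. The CM line bundle of a family $\pi:\X\to B$ is
$$\lambda=-\pi_*\big(c_1(-K_{\X/B})^4\big).$$
Equivalently, $\det\pi_*\cO(-kK_{\X/B})=-\frac{k^4}{24}\lambda+O(k^3)$.

Let $\M^K$ be the reduced stack of K-semistable degenerations of smooth Mukai threefolds. We use the following results.

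\begin{thm}\label{known}
\begin{enumerate}
\item (\cite{LXZ,Xu}) K-semistability is an open condition, and $\M^K$ has a projective good moduli space $M^K$. A multiple of $\lambda$ descends to an ample line bundle on $M^K$.
\item (\cite[Theorems 1.1 and 1.2]{KLPZ}) The stack $\M^K$ is smooth. Its singular members form four prime divisors, whose general points are threefolds with one node.
\end{enumerate}
\end{thm}

In particular the complement of $\M\cap\M^K$ in $\M^K$ has codimension at least two. The next lemma is a form of the known fact that K-semistable limits minimize the CM degree (see \cite{Ha}). We recall the argument, whose main step goes back to Blum and Xu \cite{BX}.

\begin{lem}\label{minimal}
Let $s\in H^0(\M^K,m\lambda)$, $m\geq0$. Let $\X'$ be a family of $\Q$-Fano threefolds over a germ of a smooth curve, with general fibre in $\M^K$. Then $s$ has no pole at the origin. If $m>0$ and $s(0)\neq0$, then the central fibre $X'_0$ is K-semistable.
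\end{lem}

\begin{proof}
After a base change there is a family $\X$ with the same generic fibre and with K-semistable central fibre $X_0$. Let $t$ be the parameter, let $v=\ord_{X'_0}$, and let $a\geq0$ be the log discrepancy of $v$ for the pair $(\X,X_0)$. For divisible $k$ choose a basis $s_1,\dots,s_N$ of the relative sections of $-kK_\X$ such that the $t^{-k_i}s_i$ form a basis for $\X'$. Then $k_i=v(\{s_i=0\})-ka$.

The divisor $B=\frac1{kN}\sum\{s_i=0\}$ restricts to a basis type divisor on $X_0$. By inversion of adjunction $(\X,X_0+\delta_kB)$ is log canonical, where the thresholds $\delta_k=\delta_k(X_0)$ tend to $\delta(X_0)\geq1$. Therefore
$$\frac1{kN}\sum k_i=v(B)-a\leq a(\delta_k^{-1}-1).$$
The order of $s$ for $\X'$ minus its order for $\X$ equals $-24m\lim k^{-4}\sum k_i$, which is thus nonnegative. This proves the first claim.

If $X'_0$ is not K-semistable, it has a special test configuration with negative Futaki invariant \cite{LX}. This is given by a one parameter subgroup $\rho$ acting on a Hilbert scheme. Let $c(t)$ be the arc in that scheme defined by $\X'$. For $n\gg0$ the arc $\rho(t)c(t^n)$ tends to the central fibre of the test configuration, so it defines another family of $\Q$-Fano threefolds. If $s(0)\neq0$, the order of $s$ along the new arc is a positive multiple of the Futaki invariant. This contradicts the first claim.
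\end{proof}

\begin{cor}\label{sections}
We have $H^0(\M^K,m\lambda)=H^0(\M,m\lambda)$ for all sufficiently divisible $m\geq0$. In particular regular functions on $\M$ are constant.
\end{cor}

\begin{proof}
Sections on $\M$ extend to $\M^K$ by Theorem \ref{known}(2). Sections on $\M^K$ have no poles on $\M$ by Lemma \ref{minimal}.
\end{proof}

\section{Mukai threefolds and their nodal degenerations}

\subsection{Constructions I: Nets of quadrics}
Let $W$ be the space of linear forms in $w_0,\dots,w_3$. We view a net as a triple $q=(\xi_1,\xi_2,\xi_3)$ in $S^2W^*$. Its discriminant is the plane quartic
$$\Gamma_q=\{\det(a_1\xi_1+a_2\xi_2+a_3\xi_3)=0\}.$$
The stack of nets is $\N=[\PP(\V)/PGL_3\times PGL_4]$. Its prime divisors correspond to irreducible invariants, $\Pic(\N)_\Q$ is generated by $\cO(1)$, and $K_\N=\cO(-30)$. The invariants $I$ and $\Lambda$ are irreducible, and a general zero of $\Lambda$ lies in the span of the squares of five general points of $W^*$ (see \cite{Gi,OS}).

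Let $\cH$ be the variety of those three dimensional subspaces of $S^2W$ which are spanned by the minors of a $2\times3$ matrix of linear forms. It is smooth and projective of dimension 12, and it is a geometric quotient of the space of matrices with independent minors \cite{EPS}. Its general point is the space of equations of a twisted cubic. It carries the tautological bundle $\U$ of rank three and the bundle of linear syzygies $\E\subset\U\otimes W$ of rank two. A net $q$ gives three sections of $\U^*$, and $X_q\subset\cH$ is their zero scheme.

\begin{thm}[\cite{Mu}, {\cite[Theorem 1.1 and Section 6]{Sch}}]\label{mukai}
For general $q$ the scheme $X_q$ is a smooth Mukai threefold, and its Hilbert scheme of lines is $\Gamma_q$. Every smooth Mukai threefold is isomorphic to some $X_q$.
\end{thm}

Every smooth Mukai threefold also carries two canonical stable exceptional bundles of ranks two and three, the Mukai bundles. The space of maps from the first to the second has dimension four, and for general $q$ they are the restrictions of $\E$ and $\U$ \cite{Ku,Fa,BKM}. Let $\N^\circ\subset\N$ be the open set where $X_q$ is smooth of dimension three. We need the following precise form of Theorem \ref{mukai}.

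\begin{lem}\label{open}
The invariants $I$ and $\Lambda$ have no zeros on $\N^\circ$, and the morphism $\N^\circ\to\M^\circ$ is an isomorphism.
\end{lem}

\begin{proof}
Let $q$ be a general zero of $I$, with $\xi_1=\partial_0\partial_1$. We may choose $w_2,w_3$ so that $q$ annihilates $w_2w_3$. There are linear forms $a,b\notin\langle w_2,w_3\rangle$ such that $q$ annihilates $w_3a$ and $w_2b$. Then
$$\begin{pmatrix}w_2&0&a\\0&w_3&b\end{pmatrix}$$
defines a point of $X_q$. Under a first order deformation of this matrix the first minor stays in the ideal $(w_2,w_3)$, so it is still annihilated by $\xi_1$. Hence one of the nine equations of $X_q$ has zero differential, and $q\notin\N^\circ$. As $\N^\circ$ is open, it is disjoint from $\{I=0\}$.

Now let $q\in\N^\circ$, and restrict $\E$ and $\U$ to $X=X_q$. Their duals are globally generated, with determinant $-K_X$ and nonzero top Chern class. So they have no trivial summands, and therefore they are stable. Since stable limits are unique, they are the Mukai bundles.

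We claim that every $\xi\in S^2W^*$ vanishing on $X$ lies in the net. The conormal bundle of $X$ is $\U^{\oplus3}$ and $\U$ is simple. After subtracting an element of the net, we may thus assume that $\xi$ vanishes to order $j\geq2$ along $X$. Its leading term is a section of $S^j(\U^{\oplus3})\otimes\U^*$, which is semistable of negative slope. Hence $\xi=0$.

Suppose that $q$ is a general zero of $\Lambda$, contained in $\langle p_1^2,\dots,p_5^2\rangle$. The twisted cubics through the five points $p_i$ form a surface in $X$. The section $p_1^2$ of $\U^*$ vanishes on this surface, and it is nonzero on $X$ by the claim. This contradicts stability, so $\N^\circ$ is disjoint from $\{\Lambda=0\}$.

Finally, the natural map $W^*\to\Hom(\E,\U)$ is injective. Indeed, if $p\neq0$ were in its kernel, all fibres of $\U$ would lie in $S^2(p^\perp)\cap q^\perp$. This space has dimension three because $I(q)\neq0$, so $X$ would be a point. The map is therefore an isomorphism. Thus $X$ determines its embedding in $\cH$ up to $PGL_4$, and by the claim it determines the net. So $\N^\circ\to\M^\circ$ is bijective on points and on stabilizers, and we conclude by Zariski's main theorem.
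\end{proof}

\subsection{Constructions II: Threefolds with one node}

\begin{thm}[{\cite[Theorem 1.2]{Pr}, see also \cite{DeK}}]\label{prokhorov}
Mukai threefolds with one node form four irreducible families, each with five moduli. The two small resolutions $Y$, $Y^+$ of such a threefold are as follows.
\begin{enumerate}
\item Both are blow-ups of $\PP^3$ along rational quintic curves.
\item $Y$ is the blow-up of a smooth quadric along a nondegenerate rational quintic curve, and $Y^+$ is a conic bundle over $\PP^2$.
\item $Y$ is the blow-up of the quintic del Pezzo threefold $V_5$ along a rational quartic curve, and $Y^+\to\PP^1$ is a del Pezzo fibration of degree six.
\item $Y=\PP(\mathcal F)$ for a stable bundle $\mathcal F$ of rank two on $\PP^2$ with $c_1=0$, $c_2=4$, and $Y^+\to\PP^1$ is a del Pezzo fibration of degree five.
\end{enumerate}
\end{thm}

Accordingly $D=D_1+\dots+D_4$ on $\M$. A node of any $X\in\M$ has \emph{type} $i$ if its branch lies in $D_i$.

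In the first three cases we denote the blown-up curve by $C$ and the exceptional divisor by $E$. The flopping curve is then the strict transform of the unique $n$-secant line $L$ of $C$, where $n=4,3,2$ respectively. Let $H$ and $H^+$ be the classes on $Y$ coming from the ample generators on the targets of the two contractions. The base locus of $|H^+|$ on $Y$ is the flopping curve, and
\begin{equation}\label{link}
-K_Y=H+H^+\ \text{ in cases 1--3},\qquad -K_Y=H+2H^+\ \text{ in case 4}.
\end{equation}
The classes $K_Y$ and $H^+$ generate $\Pic Y$. The pair $(K_Y^2H^+,\,-K_Y(H^+)^2)$ equals $(11,4)$, $(9,2)$, $(6,0)$, $(5,0)$ in the four cases.

\begin{lem}\label{type}
Let $p$ be a node of $X\in\M$.
\begin{enumerate}
\item The normal bundle of the branch of $D$ given by $p$ is, up to torsion, the restriction of the relative anticanonical bundle to the node.
\item Let $F$ be a Weil divisor on $X$ which fails to be Cartier exactly at $p$, and put $d(F)=(K_X^2F)^2+22K_XF^2$. If $d(F)$ equals $33$, $37$, $36$ or $25$, then $p$ has type $1$, $2$, $3$ or $4$ respectively.
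\end{enumerate}
\end{lem}

\begin{proof}
1. The tangent cone at $p$ is given by a nondegenerate quadratic form on a four dimensional space $V$, with values in the normal line $N$ of the branch. Hence $(\det V)^2\simeq N^4$, and the fibre of $-K_X$ at $p$ is $\det V\otimes N^{-1}$.

2. Take a small resolution of $p$ alone. Deformations of $X$ which keep $p$ lift to it \cite{Fr}, and line bundles extend because $H^2(\cO)=0$. So we may assume that $p$ is the only node. Then $F=jK_Y+kH^+$, and $d(F)$ is $k^2$ times $33$, $37$, $36$ or $25$. None of these numbers is a square multiple of another.
\end{proof}

\section{Three test families}\label{tests}

A family over $\PP^1$ defines a linear function on $\Pic(\M)_\Q$, namely the degree. A threefold with a $\C^*$ action defines another, namely the weight.

\begin{pro}\label{table}
There are three linear functions on $\Pic(\M)_\Q$ with the following values.
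$$\begin{array}{c|rrrr|r|r}
&D_1&D_2&D_3&D_4&K_\M+D&\lambda\\\hline
\mathrm{(a)}&2&0&-4&0&0&-10\\
\mathrm{(b)}&0&5&0&-1&-1&16\\
\mathrm{(c)}&0&-1&4&1&1&44
\end{array}$$
\end{pro}

The proof occupies this section.

\subsection{A toric threefold}
We use the nodal toric degeneration found by Galkin \cite{Ga}. In the space $\sum m_i=0$ of $\mathbb R^4$, with the lattice of integral points, consider the reflexive polytope
$$P=\{\,|m_i|\leq1,\quad m_i+m_j\leq1\ \text{ for } i<j,\ (i,j)\neq(1,2)\,\}.$$
It is an octahedron of volume $16/3$ from which five of the six corners have been cut off, each of volume $1/3$. So the toric variety $X$ has degree 22. Let $A_i$, $B_i$, $C_{ij}$ be the divisors given by the facets $m_i=1$, $m_i=-1$, $m_i+m_j=1$.

The vertices of $P$ are $\mu=(1,1,-1,-1)$ and the twelve differences $\e_i-\e_l$ of basis vectors. The four with $i\leq2<l$ are smooth points, and the other nine vertices are nodes. A divisor $\sum a_iA_i+\sum b_iB_i+\sum c_{ij}C_{ij}$ is Cartier at the node $\e_i-\e_l$, respectively $\mu$, if and only if
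$$a_i+b_l=c_{ij}+c_{ik},\qquad\text{respectively}\qquad a_1+a_2=b_3+b_4,$$
where $\{i,j,k,l\}=\{1,2,3,4\}$. The first eight equations express all coefficients through $a_3,a_4,b_1,b_2,c_{34}$, and the last one then reads $a_3+a_4=b_1+b_2$. Hence $\Pic X$ has rank $13-9-3=1$, and $X\in\M$.

A general anticanonical surface meets each toric divisor in a $(-2)$-curve. This curve has degree 1 for a triangular facet and degree 2 for a quadrilateral. Two such curves meet once if the facets share an edge, and are disjoint otherwise. The divisor
$$F=A_1+A_2+A_3+B_4+C_{13}+C_{23}$$
fails to be Cartier only at $\mu$. Its trace on the surface has degree 11 and square $-12+16=4$, so $d(F)=33$ and $\mu$ has type 1. The divisor $A_2+B_4+C_{23}$ fails to be Cartier only at $\e_3-\e_1$. Its trace has degree 6 and square 0. By symmetry the four nodes $\e_i-\e_l$ with $l\leq2<i$ have type 3.

Let $\C^*$ act with weights $m_1+m_2$. The weight of $-K_X$ is $2$ at $\mu$, $-1$ at each of these four nodes, and $0$ at the remaining nodes. Lemma \ref{type} gives the first four entries of row (a).

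No facet has interior lattice points, so $\mathrm{Aut}^0(X)$ is the torus. The versal deformation space thus has dimension nine, and its tangent space is the sum of the normal lines of the nine branches. Hence $K_\M+D$ has weight zero. Finally $P$ is the union of a centrally symmetric polytope and the corner at $\mu$, on which $m_1+m_2$ has mean value $5/4$. So the weight of $\lambda$ is $-24\int_P(m_1+m_2)=-10$.

\subsection{Quintic curves on quadrics}\label{quadrics}
Let $C\subset\PP^4$ be the projection of the rational normal quintic from a point $k\in\PP^5$ outside its secant variety. It lies on a smooth cubic scroll $S$ whose directrix $L$ is the trisecant of $C$, and $C\cup L$ is cut on $S$ by a quadric. Thus the quadrics through $C$ form a $\PP^3$ with base scheme $C\cup L$, and those containing $S$ form a plane in it.

Let $Q$ be one of these quadrics, either smooth or of rank four with vertex outside $C\cup L$. Let $Y$ be its blow-up along $C$, and let $H$ be the hyperplane class. The base scheme of $|2H-E|$ is the strict transform $\tilde L$ of $L$, and $(2H-E)\tilde L=-1$. Hence $-K_Y=H+(2H-E)$ is nef, of degree 22, and zero only on $\tilde L$. The bundle $N^*_{\tilde L}(-1)$ is globally generated of degree zero, so $N_{\tilde L}=\cO(-1)^{\oplus2}$. Contracting $\tilde L$ we get a threefold $X(C,Q)\in\M$ with a node $p$. Since $d(H)=13^2-22\cdot6=37$, this node has type 2.

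If $Q$ is a cone, its vertex is a second node. Take a general plane $\Pi\subset Q$ in the ruling whose general member misses $L$. The divisor it defines has $d(\Pi)=(9-\Pi\cdot C)^2$. If $S\not\subset Q$, then $\Pi\cap C=\Pi\cap S$ has length three, and the vertex has type 3. If $S\subset Q$, then $\Pi\cap S$ is a conic meeting $C$ four times, and the vertex has type 4.

Let $\T$ be the stack of pairs $(k,Q)$ modulo $PGL_2$. Deformations of $(C,Q)$ are the same as deformations of $Y$, and these are the deformations of $X(C,Q)$ which keep $p$ \cite{Fr}. So $\T$ is \'etale over a branch of $D$. By adjunction
\begin{equation}\label{adj}
(K_\M+D)|_\T=K_\T+D',
\end{equation}
where $D'$ is the divisor of singular quadrics.

Put $A=-K_Q$ and $c_i=c_i(N_{C/Q})$. In families, or equivariantly, the blow-up formula gives
\begin{equation}\label{blowup}
-\lambda=\int_QA^4+\int_C(-6A^2+4Ac_1-c_1^2+c_2).
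\end{equation}

\subsection{A threefold with a $\C^*$ action}\label{action}
Let $z_0,z_1,z_2,z_4,z_5$ be coordinates on $\PP^4$, where $z_i$ has weight $i$, and let $e_i$ be the coordinate points. Take
$$C=\{(1:s:s^2:s^4:s^5)\},\qquad Q_0=z_0z_5-z_1z_4 .$$
The scroll is given by $Q_0$, $z_0z_2-z_1^2$ and $z_1z_5-z_2z_4$. The fourth quadric is $z_0z_4-z_2^2$, and $L$ joins $e_4$ to $e_5$. The vertex $e_2$ is a node of type 4.

Equivariantly $A=3H-7$. This has weight $5$ at $e_4\in L\setminus C$ and weight $-1$ at $e_2$, which gives the first four entries of row (b).

The tangent weights of $\PP^5$ at $k$ are $3,2,1,-1,-2$. Those of the $\PP^3$ of quadrics at $Q_0$ are $-3,-1,1$. So $K_\T$ has weight zero, and $K_\M+D$ has weight $-1$ by (\ref{adj}).

We have $\int_{Q_0}H^3=2$ and $\int_{Q_0}H^4=2\cdot12-5=19$, so $\int_{Q_0}A^4=27$. The weights of $T_C$, $N_{C/Q_0}$ and $A$ are $1$, $(3,4)$, $8$ at $e_5$, and $-1$, $(-2,-4)$, $-7$ at $e_0$. By localization the second integral in (\ref{blowup}) is $-197+154=-43$. Hence $\lambda$ has weight $16$.

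\subsection{A pencil}
Fix a general $C$ and let $Q$ move in a general pencil. Since the nodal curve $C\cup L$ is cut out by quadrics, the base surface of the pencil is smooth. So the pencil contains five cones of rank four, with vertices outside the base surface. Exactly one of them contains $S$. Hence $D_3$ has degree 4 and $D_4$ has degree 1.

Let $t$ be the class of a point of the pencil. Then $A=3H-t$, and by Lemma \ref{type} the degree of $D_2$ is $-1$. The degree of $K_\T$ is $-4$, so that of $K_\M+D$ is $1$.

We have $\int A^4=(3H-t)^4(2H+t)=-135$. If $o$ is the class of a point of $C$, then on $C\times\PP^1$
$$A=15o-t,\qquad 1+c_1+c_2=\frac{1+23o}{1+10o+t}=1+(13o-t)-3ot .$$
The second integral in (\ref{blowup}) is $180-112+26-3=91$. So $\lambda$ has degree 44. This gives row (c) and proves Proposition \ref{table}. \qed

\section{The Hilbert scheme of lines near the boundary}\label{lines}

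Let $X$ be a general point of $D_i$, and let $\X\to T$ be its versal deformation. Both $\X$ and $T$ are smooth, and $\dim T=6$. Let $t$ be an equation of $D_i$ in $T$.

\begin{pro}\label{quartics}
The Hilbert schemes of lines of the smooth fibres of $\X$ extend to a family of plane quartics over $T$. For $i=1,2,3,4$ its central fibre is respectively
\begin{enumerate}
\item the union of two smooth conics meeting transversally;
\item the union of a smooth cubic and a transversal line;
\item an irreducible quartic with one node;
\item a smooth quartic.
\end{enumerate}
Near each node the family has the form $\alpha\beta=t$ if $i\leq2$, and $\alpha\beta=t^2$ if $i=3$.
\end{pro}

\begin{proof}
\emph{The lines on $X$.} They correspond to the irreducible curves $\ell\subset Y$ with $-K_Y\ell=1$. By (\ref{link}) there are two kinds. Those with $H\ell=0$ occur for $i\leq3$ and are the fibres $f_c$ of $E\to C$. The others have $H\ell=1$ and $H^+\ell=0$. They miss the flopping curve and lie in fibres of the contraction of $Y^+$. For $i\leq3$ they are the strict transforms of the $(n-1)$-secant lines of $C$. We show that curves of the second kind are parametrized by an open subset of a smooth connected curve $\Gamma$.

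For $i=1$ the curve $C$ is the projection of the rational normal quintic from a general line $\Gamma\subset\PP^5$. Each point of $\Gamma$ lies in a unique trisecant plane, and these planes give all trisecants of $C$. The four points $p_j$ of $C\cap L$ span a $\PP^3\subset\PP^5$, in which $\Gamma$ is a general line. The trisecant specializes to $L$ at the four points where $\Gamma$ meets the faces of the tetrahedron with vertices $p_j$. Their cross ratio is independent of that of the $p_j$ on $C$.

For $i=2$ let $c(s)$ parametrize $C$. The secants lying on the quadric $Q$ form the plane cubic
$$\Gamma=\{Q(c(s),c(s'))/(s-s')^2=0\}\subset S^2C=\PP^2 .$$
As $Q$ varies, the base points of these cubics are the three pairs contained in $C\cap L=\{p_1,p_2,p_3\}$. If all the cubics were singular at $p_1+p_2$, the tangent line at $p_1$ would lie in the tangent plane of $C\cup L$ at $p_2$. Then the divisor $2p_1+2p_2+p_3$ would lie in a plane, which is impossible for a nondegenerate quintic in $\PP^4$. So $\Gamma$ is smooth by Bertini's theorem.

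For $i=3$ let $\Gamma$ be the curve of pairs formed by a point of $C$ and a line of $V_5$ through it (compare \cite{TZ}). The lines on $V_5$ form a plane, and the universal line is a triple cover of $V_5$ branched along a quadric section \cite{FN}. The general curve $C$ is free, hence transversal to the branch divisor. So $\Gamma$ is smooth and $\chi(\cO_\Gamma)=-1$. A line in the plane of lines sweeps out a hyperplane section, so $\Gamma$ maps birationally onto a plane quartic. If $\Gamma$ were disconnected, the genera of its components would add up to at least three, which is impossible for a reducible quartic. Thus $\Gamma$ is connected of genus two. The curve $C\cup L$ is cut by two general hyperplanes through $L$, so $C\cap L$ consists of two distinct points. They give the unique node of the quartic.

For $i=4$ the curves $\ell$ are the negative sections over the jumping lines of $\mathcal F$. For general $\mathcal F$ these lines form a smooth quartic $\Gamma$ \cite{Ba}.

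For $i\leq3$ write $C\cap L=\{p_1,\dots,p_n\}$. The curve $\Gamma$ has $n$ points at which the secant becomes $L$, with all points but one, say $p_j$, marked. The strict transforms of the secants then specialize to $\tilde L+f_{p_j}$. Hence in the Hilbert scheme $F(X)$ of lines on $X$ the images of $C$ and $\Gamma$ meet in at least $n$ distinct points. These points are lines through the node of $X$.

\smallskip
\emph{The scheme structure.} Let $F\to T$ be the relative Hilbert scheme of lines. Since $\chi(N_{\ell/\X})=7$ and the fibres are curves, $F$ is a local complete intersection of dimension seven, flat over $T$. By Theorem \ref{mukai} the curve $F(X)$ is therefore connected and Cohen-Macaulay, of arithmetic genus three.

A general line of either kind is a fibre of a blow-up, a component of a general singular conic of a conic bundle, or a $(-1)$-curve on a smooth del Pezzo fibre. Its normal bundle is $\cO\oplus\cO(-1)$, so $F(X)$ is reduced. For $i\leq3$ we have $g(\Gamma)+n-1=3$. It follows that $F(X)=C\cup\Gamma$, with exactly $n$ nodes and no other singularities. For $i=4$ we get $F(X)=\Gamma$.

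Let $\ell$ be one of these nodes. A tangent vector to $F$ at $\ell$ is a section of $N_{\ell/\X}$, and $dt$ turns it into a constant function on $\ell$. This constant is zero, because $\ell$ passes through the node of $X$, where $dt$ vanishes. So the tangent space of $F$ has dimension at most $2+5$, and $F$ is smooth at $\ell$. As $X$ is general, the node of $F(X)$ persists along $t=0$. Hence the local equation of $F$ is $\alpha\beta=t$.

\smallskip
\emph{The canonical model.} For $i=1$ the curve $F(X)$ is not hyperelliptic, since the two cross ratios differ. Its canonical model is a pair of conics. For $i=2$ the canonical model is a cubic and a line. For $i=3$ stabilization contracts $C$ and produces the nodal quartic found above. The two nodes $\alpha\beta=t$ then merge into $\alpha\beta=t^2$. In every case the relative canonical model is the required family.
\end{proof}

\section{The boundary divisors}\label{boundary}

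Since $K_\N=\cO(-30)$, there is a rational volume form $\Omega$ on $\N$ with a simple pole along $I=0$ and no other zeros or poles. We first describe it locally. The coordinates below are familiar from the theory of spin curves.

Let $q_0$ be a net whose discriminant has at most nodes. Such a quartic is stable, and $q_0$ has finite stabilizer. On the deformation space of the quartic choose coordinates $s_1,\dots,s_r,y_1,\dots,y_{6-r}$, where $s_j$ smooths the $j$-th node. Number the nodes so that the corresponding quadric has rank two for $j\leq k$ and rank three for $j>k$.

\begin{lem}\label{chart}
On a chart of $\N$ at $q_0$ there are functions $x_1,\dots,x_k$ with $s_j=x_j^2$ such that $x_1,\dots,x_k,s_{k+1},\dots,s_r,y_1,\dots,y_{6-r}$ are coordinates. Up to a unit, $I=x_1\cdots x_k$.
\end{lem}

\begin{proof}
Near a node with $j\leq k$ the matrix of the net reduces to an invertible block and a block $\left(\begin{smallmatrix}\alpha&\gamma\\\gamma&\beta\end{smallmatrix}\right)$. We may assume that $\alpha,\beta$ are coordinates on the plane and that, for $q=q_0$, the entry $\gamma$ vanishes to second order. Let $x_j$ be the value of $\gamma$ at $\alpha=\beta=0$. The critical value of $\alpha\beta-\gamma^2$ is $x_j^2$ times a unit, so after rescaling $s_j=x_j^2$. A nearby net contains a quadric of rank two exactly when some $x_j$ vanishes. Hence $I$ divides $x_1\cdots x_k$.

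The canonical class of the stack of quartics is $\cO(-15)$. So the Jacobian of the generically finite map $q\mapsto\Gamma_q$ is a nonzero invariant of degree $4\cdot15-30=30$. By the above it vanishes on $I=0$, so it is a constant multiple of $I$. On the other hand it equals $2^kx_1\cdots x_k$ times the Jacobian of the functions in the statement. Therefore the latter is a unit.
\end{proof}

By Lemma \ref{open} we may view $\Omega$ as a rational form on $\M$, with divisor $\sum(a_i-1)D_i$ for some integers $a_i$. Then
\begin{equation}\label{logK}
K_\M+D=\sum a_iD_i .
\end{equation}
Let $v_i$ denote the order along $D_i$.

\begin{pro}\label{valuations}
We have $(a_1,a_2,a_3,a_4)=(0,0,0,1)$ and
$$v_1=\tfrac12\mult_{\Sigma_{2,2}},\qquad v_2=\tfrac12\mult_{\Sigma_{1,3}},\qquad v_3=\ord_I .$$
The valuation $v_4$ is the order along a prime divisor of $\N$ different from $\{I=0\}$.
\end{pro}

\begin{proof}
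We keep the notation of Section \ref{lines}. By Wall \cite{Wa}, a net is $SL_4$-semistable if and only if its discriminant is not identically zero. Hence the discriminant is a morphism on the projective variety $\PP(\V)/\!/SL_4$. So, near a general point of $t=0$, there is a cover $T'\to T$ with $t=\tau^e$ on which the family of nets extends, with the discriminants described in Proposition \ref{quartics}. We get a map from $T'$ to a chart as in Lemma \ref{chart}, and we extend $v_i$ by $v_i(\tau)=1/e$.

Up to a unit $\Omega=s_{k+1}\cdots s_r\,\omega$, where
$$\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_k}{x_k}\wedge\frac{ds_{k+1}}{s_{k+1}}\wedge\dots\wedge\frac{ds_r}{s_r}\wedge dy_1\wedge\dots\wedge dy_{6-r}.$$
The pull-back of $\omega$ has at most a simple pole along $\tau=0$, and that of $\Omega$ has order $ea_i-1$. Hence $a_i\geq0$. Since $v_i(s_j)>0$, equality forces $k=r$ and a nonzero residue of $\omega$.

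Now apply Proposition \ref{table} to (\ref{logK}):
$$2a_1-4a_3=0,\qquad 5a_2-a_4=-1,\qquad -a_2+4a_3+a_4=1 .$$
The last two equations give $a_2+a_3=0$. So $a_1=a_2=a_3=0$ and $a_4=1$.

Let $i\leq3$. Then $k=r$, and by Proposition \ref{quartics} all $v_i(x_j)$ are equal: to $\frac12$ for $i\leq2$, and to $1$ for $i=3$. The residue of $\omega$ is a multiple of the restriction to $\tau=0$ of
$$d\log\frac{x_2}{x_1}\wedge\dots\wedge d\log\frac{x_r}{x_1}\wedge dy_1\wedge\dots\wedge dy_{6-r}.$$
As it is nonzero, the divisor $\tau=0$ dominates the exceptional divisor of the blow-up of $Z=\{x_1=\dots=x_r=0\}$. Therefore $v_i=v_i(x_1)\mult_Z$.

For $i=3$ we have $Z=\{I=0\}$. For $i\leq2$ take a net in $Z$. Its discriminant has two components, and the quadrics at their common points have rank two. So the cokernel of the net is the direct sum of two sheaves, one on each component. The net is the symmetric minimal resolution of this cokernel \cite{Be}, hence it is block diagonal. The varieties $\Sigma_{2,2}$ and $\Sigma_{1,3}$ are irreducible, of dimensions $18+8$ and $21+6$. Their codimensions are thus $4$ and $3$, the same as that of $Z$. So $Z$ is an open piece of $\Sigma_{2,2}$ for $i=1$ and of $\Sigma_{1,3}$ for $i=2$.

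For $i=4$ we have $r=0$. The discriminant map is \'etale, so no ramified cover is needed, and $\Omega$ is a regular volume form on the chart. The equality $a_4=1$ says that $T\to\N$ is \'etale at a general point of $t=0$. This gives the last claim.
\end{proof}

\begin{pro}\label{units}
The only prime divisors of $\N$ outside $\N^\circ$ are $\{I=0\}$ and $\{\Lambda=0\}$, and $v_4=\ord_\Lambda$. The space $\Pic(\M)_\Q$ is generated by the $D_i$ with the single relation $2D_1-D_2+D_3-5D_4=0$, and
$$5\lambda=93D_1+16D_2+59D_3 .$$
\end{pro}

\begin{proof}
The divisor of a unit on $\M^\circ$ is annihilated by the three functions of Proposition \ref{table}. So it is proportional to $2D_1-D_2+D_3-5D_4$. By Lemma \ref{open} the function $u=I/\Lambda^5$ is such a unit, and $v_3(u)=1$. Hence $v_4(u)=-5$, and the prime divisor in Proposition \ref{valuations} is $\{\Lambda=0\}$.

Suppose that $\{P=0\}$ is a third prime divisor outside $\N^\circ$. Then $P^6/\Lambda^{\deg P}$ is a unit on $\M^\circ$ of order zero along $D_3$, hence along every $D_i$. By Corollary \ref{sections} it is constant, which is absurd.

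Since $I$ has no zeros on $\N^\circ$, we have $\Pic(\M^\circ)_\Q=0$. So the $D_i$ generate $\Pic(\M)_\Q$, and the relations come from units. Write $\lambda=b_1D_1+b_2D_2+b_3D_3$. Proposition \ref{table} gives
$$2b_1-4b_3=-10,\qquad 5b_2=16,\qquad -b_2+4b_3=44,$$
and the formula follows.
\end{proof}

\begin{rqe}
These numbers can be checked. By Lemma \ref{chart} we have $v_1(I)=2$ and $v_2(I)=\frac32$. The divisor of $u$ then shows that $\Lambda$ vanishes on $\Sigma_{1,3}$ but not on $\Sigma_{2,2}$. This agrees with the classical expression of $\Lambda$ as the Pfaffian of a $12\times12$ matrix, which splits into blocks of sizes $3,9$ in the first case and $6,6$ in the second.
\end{rqe}

\section{The ring of invariants and K-semistable degenerations}\label{ring}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m=5n$ be sufficiently divisible. By Corollary \ref{sections} and Proposition \ref{units}, $H^0(M^K,m\lambda)$ is the space of invariant rational functions $g$ on $\PP(\V)$ which are regular on $\N^\circ$ and satisfy
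$$v_1(g)\geq-93n,\quad v_2(g)\geq-16n,\quad v_3(g)\geq-59n,\quad v_4(g)\geq0 .$$
This identification respects products. Regularity on $\N^\circ$ and the last two conditions say exactly that $g=P/I^{59n}$ for an invariant polynomial $P$ of degree $1770n=354m$.

By Lemma \ref{chart} the multiplicities of $I$ along $\Sigma_{2,2}$ and $\Sigma_{1,3}$ are 4 and 3. By Proposition \ref{valuations} the first two conditions become
\begin{align*}
\mult_{\Sigma_{2,2}}P&\geq(4\cdot59-2\cdot93)n=10m,\\
\mult_{\Sigma_{1,3}}P&\geq(3\cdot59-2\cdot16)n=29m .
\end{align*}
Thus $H^0(M^K,m\lambda)=R_m$. Since $\lambda$ is ample on $M^K$, we get the isomorphism. The section $I^{59n}$ has no zeros on $\M^\circ$, so $\M^\circ\subset\M^K$ by Lemma \ref{minimal}. By construction the map $\M^\circ\to M^K$ is evaluation of invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classes}]
The open substack $\M\cap\M^K$ contains $\M^\circ$ and the general points of all $D_i$. So its complement has codimension at least two in both smooth stacks, and they have the same Picard group. The statement follows from (\ref{logK}) and Propositions \ref{valuations} and \ref{units}.
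\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
1. One implication is the ampleness of $\lambda$. The other is Lemma \ref{minimal}.

2. On $\M$ the classes $5\lambda$ and $2\lambda$ are represented by the effective divisors
$$93D_1+16D_2+59D_3\qquad\text{and}\qquad25D_2+5D_3+93D_4,$$
which correspond to $I^{59}$ and $I^5\Lambda^{93}$. A threefold as in the statement lies outside one of them.

3. Take $C$ and $Q_0$ as in Section \ref{action}, and put $Q_t=Q_0+t(z_0z_4-z_2^2)$. For $t\neq0$ this quadric is smooth, so $X(C,Q_1)$ has a single node, of type 2. The family $X(C,Q_t)$ is $\C^*$-equivariant and meets $D_4$ transversally at $t=0$. There $D_4$ has weight $-1$ and $\lambda$ has weight $16$. A nonzero invariant section of $m\lambda$ would therefore have order $-16m$ at $t=0$. So all sections with $m>0$ vanish on this family, and $X(C,Q_1)$ is K-unstable.
\end{proof}

\section{Concluding remarks}

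Theorem \ref{main} can be compared with the classical quotient $\PP(\V)/\!/G$. The invariant $I^{59}$ satisfies the two multiplicity conditions of $R_5$ with strict inequality. Hence the complement of $D_1\cup D_2\cup D_3$ in $M^K$ is the whole affine quotient $\{I\neq0\}/\!/G$. By Theorem \ref{classes} the birational map $M^K\dashrightarrow\PP(\V)/\!/G$ contracts $D_1$ and $D_2$ to the loci of block diagonal nets. It contracts no other divisor, and its inverse contracts none.

Since Proposition \ref{units} holds on all of $\M$, it also gives the Futaki invariant of any nodal Mukai threefold with a $\C^*$ action. Let $w_i$ be the sum of the weights of $-K_X$ at the nodes of type $i$. Then $2w_1+w_3=w_2+5w_4$, and the Futaki invariant vanishes exactly when $93w_1+16w_2+59w_3=0$.

We have determined $M^K$ as a polarized variety. We have not listed the threefolds in its deeper boundary strata, and finite generation of our ring is obtained from K-stability rather than from explicit generators. This leaves the following question.

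\begin{prob}
Find generators of $\bigoplus R_m$, and describe the flips, if any, needed to pass from the blow-up of $\PP(\V)/\!/G$ along the block diagonal nets to $M^K$.
\end{prob}

\end{document}
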